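\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\mass}{\mathbf M}
\newcommand{\eps}{\varepsilon}
\newcommand{\bad}{\mathsf{Bad}}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{A linear law for the unoriented Plateau problem}
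\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma\subset\R^n$, $n\ge3$, be a Jordan curve with finite M\"obius energy $E(\Gamma)$. For every surface $M$ of least area modulo two that spans $\Gamma$ we obtain:
\begin{enumerate}
\item a linear law for the topology and the singular set: the Betti numbers of $M$ and the number of its singular points are at most $C\,E(\Gamma)$;
\item a linear law for the total curvature:
\[
\int_M|A|^2\dd\cH^2\le C\,E(\Gamma).
\]
\end{enumerate}
The constant depends only on $n$, and the curve need not be of class $C^1$. Examples show that the linear growth in (1) is optimal and that the total curvature can be infinite if the energy is infinite.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{minimizer spanning} a rectifiable Jordan curve $\Gamma\subset\R^n$ is a two-dimensional flat chain $T$ modulo two that has the least mass among all such chains with boundary $\Gamma$. Minimizers exist by Fleming's work \cite{Fleming66}. They solve Plateau's problem with no restriction on the orientability or the topological type of the surface.

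Their local structure is well understood. By a theorem of Morgan \cite{Morgan82}, the set
\[
M\coloneqq\spt T\setminus\Gamma
\]
is the image of a proper minimal immersion $\Sigma\to\R^n\setminus\Gamma$ of a smooth surface $\Sigma$. The immersion is one-to-one except over a discrete set $\sing T\subset M$, where several sheets meet orthogonally. For $n=3$ this set is empty. For the behavior at smooth boundaries we refer to Allard \cite{Allard75} and White \cite{White85}.

Since the topology of $\Sigma$ is not prescribed, one would like to estimate it from the curve. Some hypothesis is needed: Fleming \cite{Fleming56} found a rectifiable curve whose least area surface has infinite genus. Almgren and Thurston \cite{AT} found smooth unknots that bound only orientable surfaces of high genus inside their convex hulls. In the oriented problem in $\R^3$, Hardt and Simon \cite{HS} proved that the minimizers spanning a fixed smooth curve have bounded genus. Finiteness is also known for all minimal surfaces spanning a smooth curve of total curvature less than $4\pi$, see Ekholm--White--Wienholtz \cite{EWW} and Tinaglia \cite{Tinaglia}. These bounds come from compactness, and they give no rate of growth in terms of the curve.

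This leads to the following questions. Is there a geometric quantity of $\Gamma$ that controls the topology of a least area surface and the number of its singularities? How fast can they grow? Does the same quantity control the curvature up to the boundary, even when $\Gamma$ is not smooth?

We answer these questions for the unoriented problem, in every codimension. The quantity is O'Hara's \emph{M\"obius energy} \cite{OHara}
\[
E(\Gamma)\coloneqq\int_\Gamma\int_\Gamma\Big(\frac1{|y-z|^2}-\frac1{d_\Gamma(y,z)^2}\Big)\dd\cH^1(y)\dd\cH^1(z),
\]
where $d_\Gamma$ is the distance along $\Gamma$. Freedman, He, and Wang \cite{FHW} showed that it is M\"obius invariant, that $E(\Gamma)\ge4$, and that it bounds the crossing number of a knot. Curves of finite energy have Sobolev regularity $H^{3/2}$ \cite{Blatt}. They are the Weil--Petersson curves of \cite{Bishop}, and they need not be $C^1$.

We prove two estimates.

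\begin{theorem}\label{th:topology}
Let $n\ge3$, let $\Gamma\subset\R^n$ be a rectifiable Jordan curve with $E(\Gamma)<\infty$, and let $T$ be a minimizer spanning $\Gamma$. Then $\Sigma$ is diffeomorphic to the interior of a compact surface with boundary, and
\[
b_0(\Sigma)+b_1(\Sigma)+\#\sing T\le C(n)\,E(\Gamma).
\]
\end{theorem}

\begin{theorem}\label{th:curvature}
Under the same assumptions, the second fundamental form $A$ of $M$ satisfies
\[
\int_M|A|^2\dd\cH^2\le C(n)\,E(\Gamma).
\]
\end{theorem}

The constants involve no area bound, no chord-arc constant, and no modulus of smoothness. In particular, a curve in $\R^3$ bounds an embedded minimal surface whose genus or crosscap number, and whose total curvature, are at most a universal multiple of its energy. By \cite{RS} they are then also at most $C\mathcal R^{4/3}$, where $\mathcal R$ is the ropelength of the curve.

The linear growth in Theorem~\ref{th:topology} is optimal, see Example~\ref{ex:necklace}. The theorem is false for integral currents, see Section~\ref{ss:oriented}. Its proof gives a more general statement, Theorem~\ref{th:linearlaw}, which also yields finite topology for every $C^1$ curve.

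Two recent results are closest to ours. Lihn \cite{Lihn} proved \emph{interior} $L^2$ bounds for the curvature of minimizers modulo two in all dimensions, and deduced that minimizing surfaces of bounded area have finitely many diffeomorphism types. Bishop \cite{Bishop} characterized curves of finite energy by the finite total curvature of minimal surfaces in \emph{hyperbolic} space that have them as ideal boundary. There the convex hull forces the surface to be nearly vertical close to the curve. A Euclidean minimizer has no such barrier. It may turn around $\Gamma$ indefinitely, and other sheets may come arbitrarily close to $\Gamma$ or cross it.

The term \emph{linear law} comes from Almgren and Lieb \cite{AL}, who bounded the number of singularities of a minimizing harmonic map into $\mathbb S^2$ by the energy of its boundary values. We follow their general scheme: a universal local bound gives compactness, and each defect is then charged to a definite amount of a scale invariant boundary energy. The main step here is Proposition~\ref{pr:hotspots}. It shows that a range of scales on which $\Gamma$ is nearly straight carries a bounded number of defects, however long the range is. Its proof is an induction on the density with necks and bubbles, of the kind used in \cite{CN,Edelen}. The errors in the monotonicity formula need not be summable for our curves, so we use the quantization of densities instead.

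\subsection{Outline of the article}
Section~\ref{s:minimizers} collects the properties of minimizers, including the interior estimate. In Section~\ref{s:curve} we use the energy to count the balls in which $\Gamma$ is not straight. Section~\ref{s:hotspots} contains the main step. Theorem~\ref{th:topology} is proved in Section~\ref{s:linearlaw} and Theorem~\ref{th:curvature} in Section~\ref{s:curvature}. Sharpness is discussed in Section~\ref{s:final}.

\subsection{Notation}
All chains are flat chains modulo two \cite{Fleming66}, \cite[4.2.26]{Federer}. We write $\mass$ for the mass, $\|T\|$ for the mass measure, and
\[
\Theta_T(x,r)\coloneqq\frac{\|T\|(B_r(x))}{\pi r^2}.
\]
The limit as $r\to0$ is the \emph{density} at $x$. To \emph{rescale by} $(x,r)$ means to apply $z\mapsto(z-x)/r$. Derivatives in $\R^n$ are denoted by $D$ and derivatives on a surface by $\nabla$. The tangential and normal parts of a vector are $V^\top$ and $V^\perp$. The Gauss curvature of a minimal surface is $K=-\frac12|A|^2$.

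We set $\delta(z)\coloneqq\dist(z,\Gamma)$ and fix for each $z$ a nearest point $\hat z\in\Gamma$. A \emph{Whitney ball} is a closed ball $\overline B_{\delta(w)/4}(w)$ with $w\notin\Gamma$. Constants $c,C>0$ depend only on $n$ unless we say otherwise, and $\N_0=\{0,1,2,\dots\}$.

\section{Minimizers modulo two}\label{s:minimizers}

A $2$-chain $T$ of locally finite mass is \emph{minimizing} in an open set $U$ if $\|T\|(F)\le\|T+Z\|(F)$ for every compact $F\subset U$ and every cycle $Z$ supported in $F$. The restriction of a minimizing chain to a Borel set is again minimizing. A minimizer spanning $\Gamma$ lies in the convex hull of $\Gamma$.

\subsection{Interior regularity and strong convergence}
We use the following two known results.

\begin{theorem}[{\cite{Morgan82}}]\label{th:morgan}
A minimizing $2$-dimensional cone without boundary is a sum of mutually orthogonal planes. Near any point of its support that is not in the support of its boundary, a minimizing $2$-chain is a finite union of smoothly embedded minimal discs that meet only at that point.
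\end{theorem}

Here two planes are called orthogonal if every vector of one is orthogonal to every vector of the other. The singular points are those of density at least $2$.

\begin{theorem}[Compactness]\label{th:compactness}
Let $T_j$ be minimizing in open sets that exhaust $U$, and suppose that $\|T_j\|+\|\partial T_j\|$ is uniformly bounded on compact subsets of $U$. Then a subsequence converges in the local flat topology to a chain $S$ that is minimizing in $U$, and $\|T_j\|\to\|S\|$ as measures. On an open set that misses all $\spt\partial T_j$, the supports converge locally in the Hausdorff sense, and the convergence is smooth and one-sheeted near the regular points of $S$.
\end{theorem}

This follows from the compactness theorem in \cite[4.2.26]{Federer}, the comparison argument of \cite[Theorem~34.5]{Simon}, which is unchanged modulo two, and Allard's theorem \cite{Allard72}. Minimal surfaces meet spheres in null sets. Hence in our applications $\Theta_{T_j}(x_j,r_j)\to\Theta_S(x,r)$ whenever $x_j\to x$ and $r_j\to r>0$.

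\subsection{Uniform boundedness}
Finiteness of the coefficient group gives a universal area bound. Such bounds are due to Morgan \cite{Morgan86}. We need a version that allows a boundary.

\begin{lemma}\label{la:area}
If $T$ is minimizing in $B_{2r}(x)$ and $\|\partial T\|(B_{2r}(x))\le10r$, then $\Theta_T(x,r)\le C$.
\end{lemma}

\begin{proof}
Let $x=0$, $r=1$, and $m(\rho)\coloneqq\|T\|(B_\rho)$. For almost every $\rho\in(1,2)$ the boundary of $T\llcorner B_\rho$ has mass at most $m'(\rho)+10$. Apply the deformation theorem with a grid of size $s\le1$. It gives a chain $P+Q$ with the same boundary as $T\llcorner B_\rho$, where $\mass(Q)\le Cs(m'(\rho)+10)$ and $P$ is a sum of $2$-faces of the grid lying in $B_C$. Each face occurs at most once, so $\mass(P)\le Cs^{2-n}$. Projecting $P+Q$ onto $\overline B_\rho$ and using minimality, we get
\[
m(\rho)\le C_1s^{2-n}+C_1s\,(m'(\rho)+10).
\]
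We may assume $m(1)\ge40C_1$. The choice $s=(4C_1/m(\rho))^{1/(n-2)}$ then yields $m'\ge c\,m^{1+1/(n-2)}$ almost everywhere in $(1,2)$. Integration gives $m(1)^{-1/(n-2)}\ge c$.
\end{proof}

\subsection{Cones at the boundary}
The next lemma describes the boundary cones, compare \cite{White85}.

\begin{lemma}\label{la:cones}
A minimizing cone whose boundary is a line $L\ni0$ has the form $H+P_1+\dots+P_m$ with $m\ge0$. Here $H$ is a half-plane bounded by $L$, and the planes $P_i$ are orthogonal to each other and to the span of $H$.
\end{lemma}

\begin{proof}
Singular points off $L$ are isolated, so a cone has none. Its link is therefore made of finitely many great circles that miss $L$ and half circles with endpoints on $L$. The number of half-planes is odd. Any two of them form a minimizing cone without boundary, so they are opposite. Hence there is exactly one.

Let $P$ be one of the planes and $v\in\R^n$. We claim that $H+(P+v)$ is minimizing. We may assume $v\perp P$. Suppose that a cycle $Z$ supported in $B_R$ lowers its mass by $\eta>0$. Choose a compactly supported $\zeta$ on $P$ with $\zeta=1$ on $P\cap B_R$ and $|v|^2\int_P|\nabla\zeta|^2<\eta$, which is possible in two dimensions. The graph $P'$ of $\zeta v$ agrees with $P+v$ in $B_R$, and its area exceeds that of $P$ by less than $\eta$. So $H+P'+Z$ is a better competitor than $H+P$, a contradiction.

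Now take $v\in H\setminus L$ and apply Theorem~\ref{th:morgan} to the tangent cone of $H+(P+v)$ at $v$. It shows that $P$ is orthogonal to the span of $H$. The same theorem applies to $P_1+\dots+P_m$.
\end{proof}

\subsection{Monotonicity formula}

\begin{lemma}\label{la:monotonicity}
Let $S$ be minimizing in $\R^n$ with boundary a line $L$, and let $x\in L$.
\begin{enumerate}
\item The function $\Theta_S(x,\cdot)$ is nondecreasing. If it is constant on an interval, then the constant belongs to $\frac12+\N_0$.
\item Its limits at $0$ and at $\infty$ belong to $\frac12+\N_0$. If they are equal, then $S$ is a cone with vertex $x$.
\end{enumerate}
In particular, $S$ is a half-plane if $\sup_r\Theta_S(x,r)<\frac32$. If $\partial S=0$, then \textup{(1)} and \textup{(2)} hold at every point with $\N_0$ in place of $\frac12+\N_0$, and the monotonicity holds in any ball in which $S$ is minimizing.
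\end{lemma}

\begin{proof}
Let $x=0$, $m(r)=\|S\|(B_r)$, and let $S_r$ be the slice by $\partial B_r$. For almost every $r$ the cone over $S_r$ has the same boundary as $S\llcorner B_r$, so
\[
m(r)\le\tfrac r2\mass(S_r)\le\tfrac r2m'(r).
\]
This gives monotonicity. On an interval where $\Theta_S(0,\cdot)$ is constant, both inequalities are equalities. The first says that the cone over $S_r$ is minimizing and has density $\Theta_S(0,r)$, so (1) follows from Lemma~\ref{la:cones}. The second says that the radial direction is tangent to $S$. Thus $S$ is a cone if the interval is $(0,\infty)$. By Lemma~\ref{la:area} and Theorem~\ref{th:compactness}, blow-ups and blow-downs of $S$ exist. Their density ratios are constant, which proves (2). The case $\partial S=0$ is the same.
\end{proof}

\subsection{The interior estimate}
The curvature bound in the next proposition is due to Lihn \cite{Lihn}. We include a proof for surfaces, since we also have to count singular points.

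\begin{definition}
A point $p$ is a \emph{hot spot} of a sequence of Radon measures $\mu_j$ if $\mu_j(B_\rho(p))\to\infty$ for every $\rho>0$.
\end{definition}

If $\mu_j(F)\to\infty$ for a compact set $F$, then a subsequence has a hot spot in $F$. Indeed, one can take any point in the support of a weak limit of $\mu_j\llcorner F/\mu_j(F)$.

\begin{proposition}\label{pr:interior}
Let $T$ be a minimizer spanning $\Gamma$. For every Whitney ball $B$,
\[
\int_{M\cap B}\big(|A|^2+\delta^{-2}\big)\dd\cH^2+\#(B\cap\sing T)\le C.
\]
\end{proposition}

\begin{proof}
The term $\delta^{-2}$ is controlled by Lemma~\ref{la:area}. Let $\mu_T$ be the sum of $|A|^2\|T\|$ and the counting measure on $\sing T$. If the claim fails, there are chains $T_j\to S$, minimizing and without boundary in a ball, such that the measures $\mu_j\coloneqq\mu_{T_j}$ have a hot spot $p$ in this ball. Among all such sequences and hot spots, choose one for which the density $\kappa$ of $S$ at $p$ is least. By Theorem~\ref{th:compactness}, $\kappa\ge2$.

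Fix a small $\rho_0$ such that $p$ is the only singular point of $S$ in $\overline B_{\rho_0}(p)$ and $\Theta_S(p,\rho_0)<\kappa+\frac12$. Put
\[
s_j\coloneqq\inf\big\{s\in(0,\rho_0]\colon\Theta_{T_j}(y,s)\ge\kappa-\tfrac12\text{ for some }y\in\overline B_{\rho_0}(p)\big\}.
\]
Then $s_j\to0$. By monotonicity, and by compactness of the ball if $s_j=0$, there are $y_j\in\overline B_{\rho_0}(p)$ with $\Theta_{T_j}(y_j,t)\ge\kappa-\frac12$ for $2s_j<t\le\rho_0$. Limit points of $y_j$ are singular for $S$, so $y_j\to p$. Thus also $\Theta_{T_j}(y_j,t)\le\kappa+\frac12$ for these $t$ and large $j$.

Suppose that $t_j\to0$ and $s_j/t_j\to0$. By Lemma~\ref{la:monotonicity}, every limit of the rescalings by $(y_j,t_j)$ is a cone made of $\kappa$ orthogonal planes, and the convergence is smooth away from $0$. Hence there are $R,\rho>0$ with the following property for large $j$. For $Rs_j<t\le\rho$, the sphere $\partial B_t(y_j)$ contains no singular point and meets $\spt T_j$ transversally in $\kappa$ closed curves, each of total curvature at most $7$. Between two such spheres the surface consists of annuli. The Gauss--Bonnet formula gives
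\[
\mu_j\big(B_\rho(y_j)\setminus\overline B_{Rs_j}(y_j)\big)\le28\kappa .
\]
Therefore $\mu_j(\overline B_{Rs_j}(y_j))\to\infty$. A single point has measure at most $1$, so $s_j>0$. After rescaling by $(y_j,s_j)$, a subsequence converges to some $S'$ and has a hot spot $q$. The definition of $s_j$ gives $\Theta_{S'}(q,\frac12)\le\kappa-\frac12$, contrary to the choice of $\kappa$.
\end{proof}

\section{M\"obius energy and straightness of the boundary}\label{s:curve}

Let $\Gamma$ be a rectifiable Jordan curve, $\gamma$ a periodic arclength parametrization, and $R_0\coloneqq\diam\Gamma$.

\subsection{The length excess}
For $x\in\Gamma$ and $0<r\le R_0/100$ define $\alpha(x,r)\ge0$ by
\[
\alpha(x,r)^2\coloneqq\min\Big\{1,\ \sup_{y,z\in\Gamma\cap\overline B_r(x)}\frac{d_\Gamma(y,z)-|y-z|}r\Big\}.
\]
For $r>R_0/100$ put $\alpha(x,r)\coloneqq1$. Clearly
\begin{equation}\label{eq:inclusion}
\alpha(x,r)^2\le\frac{r'}r\,\alpha(x',r')^2\qquad\text{if }\overline B_r(x)\subset\overline B_{r'}(x').
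\end{equation}

\begin{lemma}\label{la:straight}
Let $x=\gamma(0)$ and $\alpha\coloneqq\alpha(x,r)<1$. There are $a\in[-2r,-r]$, $b\in[r,2r]$, and a unit vector $\tau=\tau(x,r)$ such that $\Gamma\cap\overline B_r(x)\subset\gamma([a,b])$ and
\[
|\gamma(t)-\gamma(s)-(t-s)\tau|\le3\alpha r\qquad\text{for }s,t\in[a,b].
\]
In particular, $\cH^1(\Gamma\cap\overline B_r(x))\le4r$.
\end{lemma}

\begin{proof}
Every $y\in\Gamma\cap\overline B_r(x)$ satisfies $d_\Gamma(x,y)<2r$. Let $a$ and $b$ be the smallest and the largest parameter in $[-2r,2r]$ that is mapped into $\overline B_r(x)$. The length of $\Gamma$ is at least $200r$, so $d_\Gamma(\gamma(a),\gamma(b))=b-a$. If $\tau$ is the direction of $\gamma(b)-\gamma(a)$, then
\[
\int_a^b|\gamma'-\tau|^2=2\big(b-a-|\gamma(b)-\gamma(a)|\big)\le2\alpha^2r.
\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

For $k\ge0$ let $r_k\coloneqq2^{-k}R_0$, and fix a maximal $r_k$-separated subset $\cX_k\subset\Gamma$. Bishop \cite{Bishop} showed that finite energy is equivalent to summability of the length excess over all scales. We need a linear estimate with a constant independent of the curve.

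\begin{proposition}\label{pr:squaresum}
For every $\Lambda\ge1$,
\[
\sum_{k\ge0}\sum_{x\in\cX_k}\alpha(x,\Lambda r_k)^2\le C(n,\Lambda)\,E(\Gamma).
\]
\end{proposition}

\begin{proof}
Write the integrand of $E$ as $g(y,z)/|y-z|^2$, where $g=1-|y-z|^2/d_\Gamma(y,z)^2$. We claim that for $r\le R_0/100$
\begin{equation}\label{eq:localenergy}
\alpha(x,r)^2\le\frac8{r^2}\iint_{\{|y-x|\le2r,\ r\le|y-z|\le7r\}}g\dd\cH^1\dd\cH^1 .
\end{equation}
This suffices. With $r=\Lambda r_k$, a given pair $(y,z)$ occurs for at most $C(n,\Lambda)$ pairs $(k,x)$, and $r^{-2}\le49|y-z|^{-2}$. There are at most $C(n,\Lambda)$ terms with $\Lambda r_k>R_0/100$, and $E(\Gamma)\ge4$.

Fix $y_0,z_0\in\Gamma\cap\overline B_r(x)$ and let $\sigma\coloneqq\min\{r,\,d_\Gamma(y_0,z_0)-|y_0-z_0|\}$. We shall find arcs $Y\subset\overline B_{2r}(x)$ and $Z\subset\overline B_{5r}(x)\setminus B_{3r}(x)$, both of length $r$, such that
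\begin{equation}\label{eq:twoarcs}
d_\Gamma(y,z)-|y-z|\ge\sigma\qquad\text{on }Y\times Z.
\end{equation}
On $Y\times Z$ we then have $r\le|y-z|\le7r$ and $g\ge1-|y-z|/d_\Gamma(y,z)\ge\sigma/(8r)$, which gives \eqref{eq:localenergy}. Note that $\Gamma$ contains a point $q$ with $|q-x|\ge50r$.

\textsc{Case 1:} $d_\Gamma(y_0,z_0)\ge20r$. Pick $z_1\in\Gamma\cap\partial B_{4r}(x)$. After exchanging $y_0$ and $z_0$ if necessary, $d_\Gamma(y_0,z_1)\ge10r$. Take any arcs $Y\ni y_0$ and $Z\ni z_1$ of length $r$. Then $d_\Gamma\ge8r$ on $Y\times Z$, and \eqref{eq:twoarcs} follows.

\textsc{Case 2:} $d_\Gamma(y_0,z_0)<20r$. Orient $\Gamma$ so that the shorter arc runs from $y_0$ to $z_0$. Let $Y$ end at $y_0$, and let $Z$ start at the first point after $z_0$ that lies on $\partial B_{4r}(x)$. The forward path from $y\in Y$ through $y_0$ and $z_0$ to $z\in Z$ stays in $B_{11r}(x)$. It misses $q$, so it is one of the two arcs between $y$ and $z$. By the triangle inequality its length is at least $|y-z|+\sigma$. The other arc passes through $q$ and is longer than $8r$. Again \eqref{eq:twoarcs} follows.
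\end{proof}

\subsection{Strong convergence at the boundary}

\begin{definition}
Let $0<\eps\le1$. A pair $(x,r)$ with $x\in\Gamma$ is \emph{$\eps$-straight} if $\alpha(x,r/\eps)<\eps^2$.
\end{definition}

By \eqref{eq:inclusion}, such a pair is also $\eps'$-straight for every $\eps'\in[\eps,1]$.

\begin{lemma}\label{la:blowup}
Let $(x_j,t_j)$ be $\eps_j$-straight for curves $\Gamma_j$, where $\eps_j\to0$. Let $T_j$ be minimizing with boundary $\Gamma_j$ in $B_{t_j/\eps_j}(x_j)$. After rescaling by $(x_j,t_j)$, a subsequence of $T_j$ converges as in Theorem~\ref{th:compactness} to a chain $S$ that is minimizing in $\R^n$. Its boundary is a line $L=\R\tau$, and $\dist(\cdot,\Gamma_j)\to\delta_L\coloneqq\dist(\cdot,L)$ locally uniformly.
\end{lemma}

\begin{proof}
By Lemma~\ref{la:straight}, the part of the rescaled curve in $B_{1/\eps_j}$ lies in a single arc, and the arclength parametrization of this arc is $3\eps_j$-close to $s\mapsto s\tau_j$. We may assume $\tau_j\to\tau$. The curves then converge to $L$ locally, both as sets and as flat chains, and they satisfy the length bound of Lemma~\ref{la:area} in every fixed ball for large $j$. So Theorem~\ref{th:compactness} applies.
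\end{proof}

We call $S$ a \emph{blow-up along} $(x_j,t_j)$.

\subsection{Smoothing the distance and extending the tangent}
Take a Whitney partition of unity $\{\phi_i\}$ on $\R^n\setminus\Gamma$. Thus $\phi_i$ is supported in $B_{\delta_i/10}(z_i)$, where $\delta_i=\delta(z_i)$, these balls have bounded overlap, and $|D^l\phi_i|\le C\delta_i^{-l}$ for $l=1,2$. Write $\hat z_i=\gamma(s_i)$, and let $\varrho_t$ be a standard mollifier supported in $B_t$. With a small constant $\lambda=\lambda(n)$ we define
\[
f\coloneqq\sum_i\phi_i\,(\delta*\varrho_{\lambda\delta_i}),\qquad
V\coloneqq\sum_i\phi_i\,\frac{\gamma(s_i+\delta_i)-\gamma(s_i)}{\delta_i}.
\]
When we rescale a curve, we rescale all these choices with it. No constant below depends on them.

\begin{lemma}\label{la:fV}
The function $f$ and the vector field $V$ are smooth on $\R^n\setminus\Gamma$ and have the following properties.
\begin{enumerate}
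\item $|f-\delta|\le\delta/100$, $|Df|\le2$, $|V|\le1$, and $|D^2f|+|DV|\le C/\delta$.
\item If $\overline B_{4\delta(z)}(\hat z)\subset\overline B_r(x)$ and $\alpha(x,r)<1$, then
\[
|V(z)-\tau(x,r)|+\delta(z)|DV(z)|\le C\alpha(x,r)\,r/\delta(z).
\]
\item In Lemma~\ref{la:blowup}, the rescaled objects satisfy $V_j\to\tau$ and $\limsup_j|Df_j-D\delta_L|\le\frac1{100}$, locally uniformly on $\R^n\setminus L$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\delta*\varrho_{\lambda\delta_i}-\delta|\le\lambda\delta_i$ and $\sum_iD\phi_i=0$. Hence $|f-\delta|\le C\lambda\delta$ and
\[
\Big|Df-\sum_i\phi_i\,D(\delta*\varrho_{\lambda\delta_i})\Big|\le C\lambda .
\]
For small $\lambda$ this gives the first two bounds in (1), and the others are immediate. In the setting of (3), the mollified gradients differ from those of $\delta_L$ by $o(1)$, and the latter differ from $D\delta_L$ by at most $C\lambda$. This proves the claim about $f_j$.

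If $\phi_i(z)\ne0$, then $\frac{10}{11}\delta(z)\le\delta_i\le\frac{10}9\delta(z)$, and the arc $\gamma([s_i,s_i+\delta_i])$ lies in $B_{4\delta(z)}(\hat z)$. By Lemma~\ref{la:straight} the corresponding difference quotient is within $3\alpha(x,r)r/\delta_i$ of $\tau(x,r)$. This proves (2). Applied with $r=1/\eps_j$, it gives $V_j\to\tau$.
\end{proof}

\begin{corollary}\label{co:DV}
If $T$ is a minimizer spanning $\Gamma$, then $\int_M|DV|^2\dd\cH^2\le CE(\Gamma)$.
\end{corollary}

\begin{proof}
On $M$ we have $\delta\le R_0$. So $M$ is covered by the sets
\[
\{z\in M\colon r_k/2<\delta(z)\le r_k,\ |\hat z-x|\le r_k\},\qquad k\ge0,\ x\in\cX_k.
\]
Each lies in at most $C$ Whitney balls of radius comparable to $r_k$, so it has area at most $Cr_k^2$. On it, $|DV|\le C\alpha(x,5r_k)/r_k$ by Lemma~\ref{la:fV}. Now apply Proposition~\ref{pr:squaresum}.
\end{proof}

\section{Hot spots at the boundary}\label{s:hotspots}

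In this section $T$ and $T_j$ are minimizers spanning rectifiable Jordan curves.

\subsection{Good and bad points}
A point will be good if the surface near it looks like one of the two kinds of pieces in Lemma~\ref{la:cones}.

\begin{definition}
A point $z\in M$ is \emph{good} if it is regular, if $\delta|A|<1$ and $|\nabla f|>\frac12$ at $z$, and if one of the following holds:
\begin{itemize}
\item[(C)] $|V^\top|>\frac9{10}$ and $|\langle V,\nabla f\rangle|<\frac1{10}$ at $z$;
\item[(T)] $|V^\top|<\frac1{10}$ at $z$, and the component of $M\cap\{f=f(z)\}$ through $z$ has length less than $10\delta(z)$.
\end{itemize}
We speak of \emph{collar} and \emph{transverse} points, respectively. The remaining points of $M$ form the set $\bad$.
\end{definition}

These conditions are invariant under rescaling.

\begin{lemma}\label{la:good}
Suppose that a blow-up of $T_j$ is a cone with vertex $0$. If points $z_j\in M_j$ converge after rescaling to a point $z\notin L$, then $z_j$ is good for large $j$.
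\end{lemma}

\begin{proof}
The point $z$ lies on the cone. By Lemma~\ref{la:cones} the cone is regular and flat off $L$, so the convergence is smooth there. The unit vector $D\delta_L$ is tangent to the cone. Hence the conditions on $A$ and $\nabla f$ follow from Lemma~\ref{la:fV}(3). If $z\in H$, then $\tau$ is tangent and orthogonal to $D\delta_L$, and (C) holds.

If $z$ lies on a plane $P_i$, then $\tau$ is normal. Near the annulus $P_i\cap\{|z|/2\le\rho\le2|z|\}$, in polar coordinates $(\rho,\theta)$, the surface $M_j$ is a graph that tends smoothly to zero. On this graph the quantities $|f_j/\rho-1|$, $|\partial_\rho f_j-1|$, and $|\partial_\theta f_j|/\rho$ are at most $\frac1{50}$ for large $j$. The level set through $z_j$ is thus a closed curve $\rho=\rho(\theta)$ of length less than $10\delta(z_j)$, and (T) holds.
\end{proof}

\subsection{A substitute for monotonicity}
The boundary cones have half-integer densities. As a result, the density ratio cannot increase much past an integer as the radius decreases.

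\begin{lemma}\label{la:barrier}
For every integer $m\ge1$ there is $\eps(n,m)>0$ with the following property. If $(x,t)$ is $\eps$-straight for all $t\in[s,r]$ and $\Theta_T(x,r)\le m$, then
\[
\Theta_T(x,t)\le m+\tfrac14\qquad\text{for all }t\in[s,r].
\]
\end{lemma}

\begin{proof}
By iteration it is enough to prove one step: if $(x,r)$ is $\eps$-straight and $\Theta_T(x,r)\le m$, then $\Theta_T(x,r/2)\le m$ and $\Theta_T(x,\cdot)\le m+\frac14$ on $[r/2,r]$. If this fails for arbitrarily small $\eps$, we get a blow-up $S$ with $\Theta_S(0,1)\le m$, such that either $\Theta_S(0,\frac12)\ge m$ or $\Theta_S(0,t)\ge m+\frac14$ for some $t\in[\frac12,1]$. The second case contradicts monotonicity. In the first case $\Theta_S(0,\cdot)$ equals the integer $m$ on $[\frac12,1]$, which contradicts Lemma~\ref{la:monotonicity}(1).
\end{proof}

\subsection{Bad points along a straight boundary}
For $x\in\Gamma$ and $r>0$, let $\bad_\eps(x,r)$ be the set of all $z\in\bad$ such that
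\[
\delta(z)\le r,\qquad|\hat z-x|\le r,\qquad(\hat z,t)\text{ is $\eps$-straight for all }t\in[\delta(z),r].
\]

\begin{proposition}\label{pr:hotspots}
There is $\eps=\eps(n)\in(0,1)$ such that every set $\bad_\eps(x,r)$ can be covered by $C(n)$ Whitney balls.
\end{proposition}

\begin{proof}
Call a finite set \emph{sparse} if $|z-z'|>\frac14\min\{\delta(z),\delta(z')\}$ for any two of its points. A set that cannot be covered by $j$ Whitney balls contains a sparse set of $j$ points: choose each new point outside the Whitney balls centered at the earlier ones.

Call a sequence $(T_j,F_j)$ \emph{admissible} if there are $\eps_j\to0$ such that:
\begin{itemize}
\item $0\in\Gamma_j$, the pair $(0,1)$ is $\eps_j$-straight, and $T_j$ converges to a blow-up $S$ with boundary $L$;
\item $F_j$ is a sparse set of bad points of $T_j$, and $(\hat z,t)$ is $\eps_j$-straight whenever $z\in F_j$ and $\delta(z)\le t\le1$.
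\end{itemize}
If $z_j\in F_j$ and $\delta(z_j)\le t_j\le1$, then rescaling by $(\hat z_j,t_j)$ and passing to a subsequence gives an admissible sequence again.

By a hot spot we now mean a hot spot of the counting measures on $F_j$. Since the sets $F_j$ are sparse, all hot spots lie on $L$. Suppose the proposition is false. Taking $\eps_j=1/j$, we get an admissible sequence with $\#(F_j\cap\overline B_3)\to\infty$, and hence one with a hot spot. Among all admissible sequences and their hot spots $p$, choose one for which the density $\kappa\in\frac12+\N_0$ of $S$ at $p$ is least.

\textsc{Step 1 (points of density one half).} We show that in no admissible sequence can points $z_j\in F_j$ converge to a point $q\in L$ of density $\frac12$.

Suppose they do. Choose $\sigma\le1$ with $\Theta_S(q,\sigma)<1$. We have $\hat z_j\to q$ and $\delta(z_j)\to0$. For large $j$, Lemma~\ref{la:barrier} gives
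\[
\Theta_{T_j}(\hat z_j,t)\le\tfrac54\qquad\text{for }\delta(z_j)\le t\le\sigma .
\]
By Lemma~\ref{la:monotonicity}, a blow-up along $(\hat z_j,\delta(z_j))$ is a half-plane. The rescaled points $z_j$ subconverge to a point at distance $1$ from its boundary. By Lemma~\ref{la:good} they are good, a contradiction.

It follows that $\kappa=m+\frac12$ for an integer $m\ge1$.

\textsc{Step 2 (choice of the neck).} There is $\rho_0>0$ such that $p$ is the only point of $L\cap\overline B_{\rho_0}(p)$ with density at least $\kappa$. Otherwise, by monotonicity, a tangent cone of $S$ at $p$ would have density at least $\kappa$ at a point of $L\setminus\{0\}$, contrary to Lemma~\ref{la:cones}.

Consider the radii $s\le1$ for which there is $w\in F_j\cap B_{\rho_0}(p)$ with
\begin{equation}\label{eq:selection}
\delta(w)\le s\qquad\text{and}\qquad\Theta_{T_j}(\hat w,s)\ge\kappa-\tfrac18 .
\end{equation}
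Since $p$ is a limit of points of $F_j$, every fixed $s$ qualifies for large $j$. So the infimum of these radii tends to $0$. It is positive because $F_j$ is finite. Choose $w_j$ and $s_j$ satisfying \eqref{eq:selection}, with $s_j$ at most twice the infimum, and put $y_j\coloneqq\hat w_j$.

We have $\kappa-\frac18>m+\frac14$. Lemma~\ref{la:barrier} therefore forces $\Theta_{T_j}(y_j,t)>m$ for all $t\in[s_j,1]$. Every limit point of $y_j$ has density at least $m$, hence at least $\kappa$. Thus $y_j\to p$. Fix $\sigma\le1$ with $\Theta_S(p,\sigma)<m+1$ and use Lemma~\ref{la:barrier} once more. For large $j$ we obtain
\begin{equation}\label{eq:pinching}
m<\Theta_{T_j}(y_j,t)\le m+\tfrac54\qquad\text{for }s_j\le t\le\sigma .
\end{equation}

\textsc{Step 3 (the neck contains no point of $F_j$).} We claim that there are $R,\rho>0$ such that for large $j$
\begin{equation}\label{eq:emptyneck}
F_j\cap B_\rho(y_j)\subset B_{Rs_j}(y_j).
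\end{equation}
Otherwise, along a subsequence there are $z_j\in F_j$ for which $t_j\coloneqq|z_j-y_j|$ satisfies $t_j\to0$ and $t_j/s_j\to\infty$. Rescale by $(y_j,t_j)$ to get a new admissible sequence. The only element of $\frac12+\N_0$ in $[m,m+\frac54]$ is $\kappa$. By \eqref{eq:pinching} and Lemma~\ref{la:monotonicity}, the new limit is a cone with vertex $0$. The points $z_j$ subconverge to a point $z$ with $|z|=1$. If $z$ is off the boundary line, this contradicts Lemma~\ref{la:good}. If $z$ is on the line, it has density $\frac12$, and this contradicts Step~1.

\textsc{Step 4 (conclusion).} Since $p$ is a hot spot, \eqref{eq:emptyneck} gives $\#(F_j\cap B_{Rs_j}(y_j))\to\infty$. Rescaling by $(y_j,s_j)$ yields an admissible sequence with a limit $S'$ and a hot spot $q$. By the choice of $\kappa$, the density of $S'$ at $q$ is at least $\kappa$. Pick $z_j\in F_j$ whose rescalings tend to $q$. Then $z_j\to p$, $\delta(z_j)/s_j\to0$, and
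\[
\Theta_{T_j}(\hat z_j,s_j/4)\to\Theta_{S'}(q,\tfrac14)\ge\kappa .
\]
So \eqref{eq:selection} holds with $w=z_j$ and $s=s_j/4$ for large $j$. This radius is smaller than the infimum, a contradiction.
\end{proof}

\section{The linear law: topology and singular set}\label{s:linearlaw}

Let $\eps=\eps(n)$ be as in Proposition~\ref{pr:hotspots}. We count the balls in which the curve is bent:
\[
N(\Gamma)\coloneqq\#\big\{(k,x)\colon k\ge0,\ x\in\cX_k,\ \alpha(x,2r_k/\eps)\ge\eps^2/2\big\}.
\]
Proposition~\ref{pr:squaresum} gives $N(\Gamma)\le CE(\Gamma)$. Hence the next result contains Theorem~\ref{th:topology}. It also applies to all $C^1$ curves, since for them $\alpha(x,r)\to0$ uniformly as $r\to0$.

\begin{theorem}\label{th:linearlaw}
Let $T$ be a minimizer spanning a rectifiable Jordan curve $\Gamma$ with $N(\Gamma)<\infty$. Then $\bad$ can be covered by $CN(\Gamma)$ Whitney balls, $\Sigma$ is diffeomorphic to the interior of a compact surface with boundary, and
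\[
b_0(\Sigma)+b_1(\Sigma)+\#\sing T\le CN(\Gamma).
\]
\end{theorem}

We shall use the Gauss--Bonnet formula through connection forms. On an oriented surface let $J$ be the rotation by a right angle. For a unit tangent field $e$ put $\omega_e\coloneqq\langle\mathrm de,Je\rangle$. Then $\mathrm d\omega_e=-K\dd\cH^2$. On a boundary circle $\beta$ with geodesic curvature $k_g$,
\begin{equation}\label{eq:kg}
\int_\beta k_g=\int_\beta\omega_e\qquad\text{if $e$ is everywhere normal or nowhere normal to $\beta$},
\end{equation}
because in both cases the angle between $e$ and the tangent has winding number zero. All computations with forms are done on the oriented double cover of $\Sigma$. This multiplies the Euler characteristic and all integrals by two, and we suppress it from the notation.

Fix a smooth function $\psi\colon\R\to[0,1]$ with $\psi=0$ on $(-\infty,\frac14]$ and $\psi=1$ on $[\frac12,\infty)$.

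\begin{proof}[Proof of Theorem~\ref{th:linearlaw}]
\textsc{Step 1 (covering the bad points).} Let $z\in\bad$. We have $\delta(z)\le R_0$, and $(\hat z,R_0)$ is not $\eps$-straight. Let $t_*$ be the infimum of all $t\in[\delta(z),R_0]$ for which $(\hat z,t)$ is not $\eps$-straight, and pick such a $t\le2t_*$. Choose $k$ with $r_k/2<t\le r_k$ and $x\in\cX_k$ with $|x-\hat z|\le r_k$. By \eqref{eq:inclusion},
\[
\eps^4\le\alpha(\hat z,t/\eps)^2\le4\alpha(x,2r_k/\eps)^2 .
\]
So $(k,x)$ is one of the pairs counted by $N(\Gamma)$. We assign $z$ to it.

Consider the points assigned to a given pair. Those with $\delta(z)>r_k/4$ lie in $\overline B_{2r_k}(x)$ and are covered by $C$ Whitney balls. For the others, $(\hat z,t')$ is $\eps$-straight for all $t'\in[\delta(z),r_k/4]$, since $t_*>r_k/4$. Cover $\Gamma\cap\overline B_{r_k}(x)$ by $C$ balls of radius $r_k/4$ with centers $x'\in\Gamma$. The remaining points lie in the sets $\bad_\eps(x',r_k/4)$, to which Proposition~\ref{pr:hotspots} applies. This proves the first claim.

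Singular points are bad. Proposition~\ref{pr:interior} therefore gives $\#\sing T\le CN(\Gamma)$.

\textsc{Step 2 (finite type).} Finitely many Whitney balls have a positive distance from $\Gamma$. So there is $t_0>0$ such that all points of $M\cap\{f\le t_0\}$ are good. The function $f\colon\Sigma\to(0,\infty)$ is proper and bounded, and it has no critical value in $(0,t_0]$. For $t\le t_0$ the set $\Sigma_t\coloneqq\{f\ge t\}$ is thus a compact surface with boundary. The gradient flow identifies $\{f\le t_0\}$ with $\partial\Sigma_{t_0}\times(0,t_0]$. Hence $\Sigma$ is diffeomorphic to the interior of $\Sigma_t$.

\textsc{Step 3 (Euler characteristic).} Let $e=\nabla f/|\nabla f|$ and $\zeta=\psi(|\nabla f|)$. The form $\zeta\omega_e$ is smooth on $\Sigma_t$, and $\zeta=1$ on $\partial\Sigma_t$. By \eqref{eq:kg} and Stokes' theorem,
\[
2\pi\chi(\Sigma)=\int_{\Sigma_t}K+\int_{\partial\Sigma_t}\zeta\omega_e
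=\int_{\Sigma_t}(1-\zeta)K+\int_{\Sigma_t}\mathrm d\zeta\wedge\omega_e .
\]
Both integrands vanish at good points. They are bounded by $C(|A|^2+|\nabla^2f|^2)$, and
\begin{equation}\label{eq:hessian}
|\nabla^2f|\le C(\delta^{-1}+|A|)
\end{equation}
by Lemma~\ref{la:fV}. Step~1 and Proposition~\ref{pr:interior} give $|\chi(\Sigma)|\le CN(\Gamma)$.

\textsc{Step 4 (Betti numbers).} On each component of $\Sigma$ the function $f$ attains a maximum. The image of a maximum point is bad, so it lies in one of the balls $\overline B_{\delta(w)/4}(w)$ from Step~1. By the monotonicity formula for minimal surfaces, that component has area at least $\pi\delta(w)^2/16$ in $B_{\delta(w)/2}(w)$. By Lemma~\ref{la:area}, each ball serves at most $C$ components. Thus $b_0(\Sigma)\le CN(\Gamma)$. No component is closed, so $b_1(\Sigma)=b_0(\Sigma)-\chi(\Sigma)$.
\end{proof}

\section{The linear law: total curvature}\label{s:curvature}

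We now fix a curve with $E(\Gamma)<\infty$ and a minimizer $T$ spanning it. In view of Theorem~\ref{th:topology} and the Gauss--Bonnet formula, it remains to estimate $\int_{\partial\Sigma_t}k_g$. This cannot be done in absolute value, as $\Gamma$ may have infinite total curvature. We shall convert it into an integral over $\Sigma_t$ that involves $DV$. Most of the work goes into the error of this conversion.

By Proposition~\ref{pr:squaresum}, $\sum_{x\in\cX_k}\alpha(x,2r_k)^2\to0$ as $k\to\infty$. Together with \eqref{eq:inclusion} and the length bound in Lemma~\ref{la:straight}, this implies
\begin{equation}\label{eq:vanishing}
\sup_{x\in\Gamma}\alpha(x,r)\to0\qquad\text{and}\qquad\frac1r\int_\Gamma\alpha(x,r)^2\dd\cH^1(x)\to0\qquad\text{as }r\to0 .
\end{equation}

\subsection{The collar}
Let $t_0$ be as in the proof of Theorem~\ref{th:linearlaw}. The set $M\cap\{f\le t_0\}$ is a disjoint union of embedded annuli, one for each boundary circle of $\Sigma_{t_0}$. Their number is at most $b_0(\Sigma)+b_1(\Sigma)$. By continuity of $|V^\top|$, each annulus consists only of collar points or only of transverse points. Let $M_0$ be the union of the collar annuli and $T_0\coloneqq T\llcorner M_0$.

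\begin{lemma}\label{la:collar}
The chain $T_0$ is minimizing, and $\partial T_0=\Gamma$ in a neighborhood of $\Gamma$. Every blow-up of $T_0$ along pairs $(x_j,t_j)$ with $x_j\in\Gamma$ and $t_j\to0$ is a half-plane.
\end{lemma}

\begin{proof}
A transverse annulus $U$ is the limit in mass of $U\cap\{f\ge t\}$ as $t\to0$. By (T), the length of the circle $U\cap\{f=t\}$ tends to zero. Hence $\partial U$ is the circle $U\cap\{f=t_0\}$. The chain $T-T_0$ is the sum of these annuli and the image of $\Sigma_{t_0}$, so its boundary lies in $\{f=t_0\}$. This proves the first statement.

By \eqref{eq:vanishing}, the pairs $(x_j,t_j)$ are $\eps_j$-straight for some $\eps_j\to0$ with $t_j/\eps_j\to0$. So Lemma~\ref{la:blowup} applies to $T_0$. By (C) and Lemma~\ref{la:fV}(3), a blow-up $S$ satisfies $|\tau^\top|\ge\frac9{10}$ at its regular points. The same holds for a tangent cone of $S$ at infinity. By Lemma~\ref{la:cones} this cone is a half-plane, and by Lemma~\ref{la:monotonicity} so is $S$.
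\end{proof}

\subsection{Decay of the height}
For $x\in\Gamma$ let
\[
h(x,r)\coloneqq\min_\Pi\ \sup_{z\in M_0\cap B_r(x)}\frac{\dist(z-x,\Pi)}r ,
\]
where $\Pi$ runs over the linear $2$-planes. By Lemma~\ref{la:collar}, $h(x,r)\to0$ uniformly in $x$ as $r\to0$. Since $\Gamma\subset\overline{M_0}$, we may apply Lemma~\ref{la:straight} to the point at arclength $r/2$ from $x$. For small $r$ and an optimal plane $\Pi$ we get
\begin{equation}\label{eq:tauPi}
\dist(\tau(x,r),\Pi)\le2h(x,r)+6\alpha(x,r).
\end{equation}

\begin{lemma}\label{la:decay}
There is $C_0=C_0(n)$ with the following property. For every $\theta\in(0,\frac18)$ there are $C_\theta$ and $\bar r>0$, which may depend on $T$, such that
\[
h(x,\theta r)\le C_0\theta\,h(x,r)+C_\theta\,\alpha(x,r)\qquad\text{for }x\in\Gamma,\ r\le\bar r .
\]
\end{lemma}

\begin{proof}
Otherwise there are $x_j\in\Gamma$ and $t_j\to0$ with
\begin{equation}\label{eq:nodecay}
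h(x_j,\theta t_j)>C_0\theta h_j+j\alpha_j,\qquad h_j\coloneqq h(x_j,t_j),\quad\alpha_j\coloneqq\alpha(x_j,t_j).
\end{equation}
The left-hand side is at most $h_j/\theta$. Hence $h_j>0$ and $\alpha_j/h_j\to0$. Let $M_j$ and $\Gamma_j$ be the rescalings of $M_0$ and $\Gamma$ by $(x_j,t_j)$. By \eqref{eq:tauPi} we can tilt the optimal plane so that it contains $\tau(x_j,t_j)$. After a rotation we may thus assume that this vector is $e_1$ and that $|z_i|\le5h_j$ on $M_j\cap B_1$ for $i\ge3$. By Lemma~\ref{la:collar}, along a subsequence and after a reflection, $M_j$ converges to the half-plane $H=\{z_2\ge0,\ z_3=\dots=z_n=0\}$.

Fix $i\ge3$ and put $u_j\coloneqq z_i/h_j$. This function is harmonic on $M_j$. It satisfies $|u_j|\le5$ on $M_j\cap B_1$ and $|u_j|\le3\alpha_j/h_j=o(1)$ on $\Gamma_j\cap B_1$. For $|a|\le\frac14$ consider the barrier
\[
w_a(z)\coloneqq z_2+(z_1-a)^2-(z_2^2+\dots+z_n^2).
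\]
On any minimal surface, $\Delta w_a=4(|\nabla z_1|^2-1)\le0$. On $H\cap\overline B_{1/4}(ae_1)$ we have $w_a\ge|z-ae_1|^2$. By Hausdorff convergence the same holds on $\overline{M_j}\cap\overline B_{1/4}(ae_1)$, up to an error $o(1)$ that is uniform in $a$. The maximum principle gives $|u_j|\le80w_a+o(1)$ on $M_j\cap B_{1/4}(ae_1)$. Taking $a=z_1$, we obtain
\begin{equation}\label{eq:linear}
|u_j|\le80z_2+o(1)\qquad\text{on }M_j\cap B_{1/4}.
\end{equation}

Away from the $z_1$-axis the convergence $M_j\to H$ is smooth. So a subsequence of $u_j$ converges there to a harmonic function $u$ on $H\cap B_{1/4}$ with $|u|\le80z_2$. By odd reflection, there is $b\in[-80,80]$ with $|u-bz_2|\le C|z|^2$ on $H\cap B_{1/8}$. Using \eqref{eq:linear} near the axis, we conclude that
\[
\limsup_{j\to\infty}\ \sup_{M_j\cap B_\theta}|u_j-bz_2|\le C\theta^2 .
\]
Doing this for all $i\ge3$ gives $h(x_j,\theta t_j)\le(C'\theta+o(1))h_j$ with $C'=C'(n)$. For $C_0=2C'$ this contradicts \eqref{eq:nodecay}.
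\end{proof}

\begin{corollary}\label{co:error}
We have
\[
\liminf_{t\to0}\int_{M_0\cap\{f=t\}}|A|\,|V^\perp|\dd\cH^1=0 .
\]
\end{corollary}

\begin{proof}
Fix $\theta<\frac18$ with $2C_0^2\theta\le\frac12$, and let $I(r)\coloneqq r^{-1}\int_\Gamma h(x,r)^2\dd\cH^1(x)$. Lemma~\ref{la:decay} and \eqref{eq:vanishing} give $I(\theta r)\le\frac12I(r)+o(1)$ as $r\to0$. Hence $I(r)\to0$ along the sequence $r=\theta^l\bar r$.

Take a small $r$ from this sequence, and put $W\coloneqq M_0\cap\{r/200\le f\le r/100\}$. Let $z\in W$ and $x\in\Gamma\cap B_{r/10}(\hat z)$. By Lemma~\ref{la:collar}, the surface $M_0\cap B_{\delta(z)/2}(z)$ is, after rescaling, smoothly close to a flat disc. Let $\Pi$ be optimal for $h(x,r)$ and let $\nu\perp\Pi$ be a unit vector. On this disc the function $\langle\,\cdot-x,\nu\rangle$ is harmonic and bounded by $h(x,r)r$. Its gradient is $\nu^\top$ and its Hessian is $\langle A,\nu\rangle$. By interior estimates, the tangent plane at $z$ is $Ch(x,r)$-close to $\Pi$ and $r|A(z)|\le Ch(x,r)$. By Lemma~\ref{la:fV}(2) and \eqref{eq:tauPi} it follows that $|V^\perp(z)|\le C(h+\alpha)(x,r)$. Averaging over $x$, we get
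\[
|A(z)|\,|V^\perp(z)|\le\frac C{r^2}\int_{\Gamma\cap B_r(z)}(h^2+\alpha^2)(x,r)\dd\cH^1(x).
\]
Now integrate over $W$ and use Fubini's theorem and Lemma~\ref{la:area}:
\[
\int_W|A|\,|V^\perp|\dd\cH^2\le C\int_\Gamma(h^2+\alpha^2)(x,r)\dd\cH^1(x)=o(r).
\]
Since $|\nabla f|\le2$, the coarea formula provides a suitable $t\in[r/200,r/100]$.
\end{proof}

\subsection{The global estimate}

\begin{proof}[Proof of Theorem~\ref{th:curvature}]
Let $v\coloneqq|V^\top|$, and define a smooth $1$-form on $\Sigma$ by
\[
\vartheta\coloneqq\frac{\psi(v)}{v^2}\,\langle\mathrm dV,JV^\top\rangle .
\]
Since $\mathrm d(\mathrm dV)=0$, no second derivative of $V$ appears in $\mathrm d\vartheta$. The derivatives of $V^\top$ and $JV^\top$ are bounded by $C(|DV|+|A|)$. Hence
\begin{equation}\label{eq:dtheta}
|\mathrm d\vartheta|\le C|DV|\,(|DV|+|A|)\le\tfrac14|A|^2+C|DV|^2 .
\end{equation}

Let $t\le t_0$, and let $\beta$ be a component of $\partial\Sigma_t$. If $\beta$ lies in a transverse annulus, then $\vartheta=0$ on $\beta$. Its length is at most $Ct$, and $|k_g|\le|\nabla^2f|/|\nabla f|\le C/t$ by \eqref{eq:hessian} and the definition of good points. So $\int_\beta k_g\le C$. By Theorem~\ref{th:topology} there are at most $CE(\Gamma)$ such circles.

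If $\beta\subset M_0$, put $e\coloneqq V^\top/v$. By (C), this field is nowhere parallel to $\nabla f$, so \eqref{eq:kg} applies. Differentiating $V=ve+V^\perp$, we find on $M_0$
\[
\vartheta=\frac1v\langle\mathrm dV,Je\rangle=\omega_e-\frac1v\big\langle V^\perp,A(\,\cdot\,,Je)\big\rangle .
\]
Therefore $\int_\beta k_g\le\int_\beta\vartheta+C\int_\beta|A|\,|V^\perp|$.

We sum over all circles and use the Gauss--Bonnet formula, Theorem~\ref{th:topology}, and Stokes' theorem:
\begin{align*}
\frac12\int_{\Sigma_t}|A|^2&=-2\pi\chi(\Sigma)+\int_{\partial\Sigma_t}k_g\\
&\le CE(\Gamma)+\int_{\Sigma_t}\mathrm d\vartheta+C\int_{M_0\cap\{f=t\}}|A|\,|V^\perp| .
\end{align*}
The left-hand side is finite because $\Sigma_t$ is compact. By \eqref{eq:dtheta} and Corollary~\ref{co:DV},
\[
\frac14\int_{\Sigma_t}|A|^2\le CE(\Gamma)+C\int_{M_0\cap\{f=t\}}|A|\,|V^\perp| .
\]
The constants here depend only on $n$. Letting $t\to0$ along a sequence given by Corollary~\ref{co:error} completes the proof.
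\end{proof}

\section{Final remarks}\label{s:final}

\subsection{Examples}
The first example shows that no sublinear function of the energy can bound the topology.

\begin{example}\label{ex:necklace}
Take a smooth embedded curve in the tube $\R\times B^2_1\subset\R^3$ that is invariant under the unit translation and has one trefoil knot tied in each period. For large $k$, bend $k$ periods around a circle of length $k$. The result $\Gamma_k$ is a connected sum of $k$ trefoils. Its length is at most $Ck$, its curvature is at most $C$, and $d_{\Gamma_k}(y,z)\le C|y-z|$. The integrand of the energy is thus at most $C\min\{1,d_{\Gamma_k}^{-2}\}$, and $E(\Gamma_k)\le Ck$.

In $\R^3$ all boundary cones are half-planes. By \cite{Allard75}, a minimizer spanning $\Gamma_k$ is therefore a smooth compact embedded surface with boundary, and it is connected. The first homology group of the double cover of $\mathbb S^3$ branched over $\Gamma_k$ is $(\Z/3)^k$. By Gordon and Litherland \cite{GL}, this group has a presentation with $b_1(\Sigma)$ generators. Hence
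\[
b_1(\Sigma)\ge k\ge c\,E(\Gamma_k).
\]
By the convex hull property, the same example works in every $\R^n$.
\end{example}

The second example shows that finite energy is the natural hypothesis for Theorem~\ref{th:curvature}.

\begin{example}
Let $M\subset\R^3$ be the graph of a Lipschitz solution $u$ of the minimal surface equation on the unit disc. It is a minimizer, because the disc is convex. Its total curvature is comparable to $\int|D^2u|^2$, with constants depending on the Lipschitz norm. By the trace theorem, the total curvature can be finite only if the boundary values of $u$ belong to $H^{3/2}$. Boundary values of class $C^{1,a}$ produce Lipschitz solutions \cite{Giusti}, and for $a<\frac12$ they need not belong to $H^{3/2}$. So a minimizing disc with a $C^{1,a}$ boundary can have infinite total curvature.
\end{example}

\subsection{Remarks about the oriented problem}\label{ss:oriented}
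We used the coefficients modulo two for the universal area bound and for the simple structure of the cones. Both fail for integral currents, and so does Theorem~\ref{th:topology}. De Lellis, De Philippis, Hirsch, and Massaccesi \cite{DDHM} constructed a smooth Jordan curve in $\R^4$ that bounds a minimizing integral current with infinitely many interior singular points. This curve has finite energy. By Theorem~\ref{th:topology}, every minimizer modulo two that spans it has only finitely many.

\begin{thebibliography}{99}

\bibitem{Allard72} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972), 417--491.

\bibitem{Allard75} W.~K. Allard, \emph{On the first variation of a varifold: boundary behavior}, Ann. of Math. \textbf{101} (1975), 418--446.

\bibitem{AL} F.~J. Almgren and E.~H. Lieb, \emph{Singularities of energy minimizing maps from the ball to the sphere: examples, counterexamples, and bounds}, Ann. of Math. \textbf{128} (1988), 483--530.

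\bibitem{AT} F.~J. Almgren and W.~P. Thurston, \emph{Examples of unknotted curves which bound only surfaces of high genus within their convex hulls}, Ann. of Math. \textbf{105} (1977), 527--538.

\bibitem{Bishop} C.~J. Bishop, \emph{Weil--Petersson curves, $\beta$-numbers, and minimal surfaces}, Ann. of Math. \textbf{202} (2025).

\bibitem{Blatt} S.~Blatt, \emph{Boundedness and regularizing effects of O'Hara's knot energies}, J. Knot Theory Ramifications \textbf{21} (2012), 1250010.

\bibitem{CN} J.~Cheeger and A.~Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. \textbf{182} (2015), 1093--1165.

\bibitem{DDHM} C.~De Lellis, G.~De Philippis, J.~Hirsch, and A.~Massaccesi, \emph{On the boundary behavior of mass-minimizing integral currents}, Mem. Amer. Math. Soc. \textbf{291} (2023); arXiv:1809.09457.

\bibitem{Edelen} N.~Edelen, \emph{Degeneration of 7-dimensional minimal hypersurfaces which are stable or have a bounded index}, Arch. Ration. Mech. Anal. \textbf{248} (2024).

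\bibitem{EWW} T.~Ekholm, B.~White, and D.~Wienholtz, \emph{Embeddedness of minimal surfaces with total boundary curvature at most $4\pi$}, Ann. of Math. \textbf{155} (2002), 209--234.

\bibitem{Federer} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{Fleming56} W.~H. Fleming, \emph{An example in the problem of least area}, Proc. Amer. Math. Soc. \textbf{7} (1956), 1063--1074.

\bibitem{Fleming66} W.~H. Fleming, \emph{Flat chains over a finite coefficient group}, Trans. Amer. Math. Soc. \textbf{121} (1966), 160--186.

\bibitem{FHW} M.~H. Freedman, Z.-X. He, and Z.~Wang, \emph{M\"obius energy of knots and unknots}, Ann. of Math. \textbf{139} (1994), 1--50.

\bibitem{Giusti} E.~Giusti, \emph{Boundary behavior of non-parametric minimal surfaces}, Indiana Univ. Math. J. \textbf{22} (1972), 435--444.

\bibitem{GL} C.~McA. Gordon and R.~A. Litherland, \emph{On the signature of a link}, Invent. Math. \textbf{47} (1978), 53--69.

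\bibitem{HS} R.~Hardt and L.~Simon, \emph{Boundary regularity and embedded solutions for the oriented Plateau problem}, Ann. of Math. \textbf{110} (1979), 439--486.

\bibitem{Lihn} Z.~Lihn, \emph{$L^2$ curvature bounds for area-minimizing currents mod(2)}, arXiv:2609.26592.

\bibitem{Morgan82} F.~Morgan, \emph{On the singular structure of two-dimensional area minimizing surfaces in $\R^n$}, Math. Ann. \textbf{261} (1982), 101--110.

\bibitem{Morgan86} F.~Morgan, \emph{Harnack-type mass bounds and Bernstein theorems for area-minimizing flat chains modulo $\nu$}, Comm. Partial Differential Equations \textbf{11} (1986), 1257--1283.

\bibitem{OHara} J.~O'Hara, \emph{Energy of a knot}, Topology \textbf{30} (1991), 241--247.

\bibitem{RS} E.~J. Rawdon and J.~Simon, \emph{M\"obius energy of thick knots}, Topology Appl. \textbf{125} (2002), 97--109.

\bibitem{Simon} L.~Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

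\bibitem{Tinaglia} G.~Tinaglia, \emph{Curvature estimates for minimal surfaces with total boundary curvature less than $4\pi$}, arXiv:0712.1500.

\bibitem{White85} B.~White, \emph{Generic regularity of unoriented two-dimensional area minimizing surfaces}, Ann. of Math. \textbf{121} (1985), 595--603.

\end{thebibliography}

\end{document}
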